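\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\nextpar}[1]{\par\vspace{8pt}\noindent\textit{#1}.\ }
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\ft}{\mathfrak t}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}{\widetilde\nabla}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\newcommand{\tdv}{\operatorname{\widetilde{\mathrm{div}}}}

\title[An h-principle with prescribed local dissipation]{An h-principle with prescribed local dissipation for the two-dimensional Euler equations up to the Onsager exponent}
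\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Choffrut \cite{Cho} showed that every strict subsolution of the Euler equations on $\T^2$ is a weak limit of $C^\alpha$ solutions, $\alpha<1/10$, with the same total energy. We prove this for every $\alpha<1/3$, and we also prescribe the local energy dissipation, which may be any smooth function compatible with the total energy. In particular, for every $\alpha<1/3$ there are planar $C^\alpha$ flows that satisfy the local energy inequality and strictly dissipate energy. This is the strong form of Onsager's conjecture in H\"older spaces, below the endpoint, in dimension two. The oscillations in the proof are never switched on or off. They change direction along a closed path of travelling waves, driven by stresses that exchange no net energy with any streamline.
\end{abstract}

\maketitle

\section{Introduction}

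\subsection{The Euler equations, local dissipation and the h-principle}

This paper concerns continuous weak solutions of
\begin{equation}\label{euler}
\partial_tv+\dv(v\otimes v)+\nabla p=0,\qquad \dv v=0
\end{equation}
on $\T^2\times[0,T]$, where $\T^2=\R^2/2\pi\Z^2$. For such a solution the identity
\begin{equation}\label{balance}
\partial_t\frac{|v|^2}2+\dv\Big(\Big(\frac{|v|^2}2+p\Big)v\Big)=-\mu
\end{equation}
defines a distribution $\mu$, the \textbf{local dissipation} of Duchon and Robert \cite{DR}. The condition $\mu\ge0$ is the \textbf{local energy inequality}. It says that energy is created nowhere, and it holds for strong $L^3$ limits of suitable Navier--Stokes solutions. See \cite{Dri} for a recent survey.

\nextpar{Onsager's conjecture}
Onsager \cite{Ons} predicted that $1/3$ is the H\"older exponent below which ideal flows can lose energy. Above it one has $\mu=0$ in every dimension \cite{CET,DR}. In three dimensions, the constructions of De Lellis and Sz\'ekelyhidi \cite{DS13,DS14} led to Isett's non-conservative solutions for all $\alpha<1/3$ \cite{Is18}, and to an h-principle with prescribed total energy in the same range \cite{DaS,BDSV}.

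These results use flows supported on disjoint pipes, which cannot be arranged in the plane. There, Choffrut \cite{Cho} proved the h-principle for $\alpha<1/10$. Non-conservative solutions were obtained by Novack \cite{Nov} for $\alpha<1/5$ and by Giri and Radu \cite{GR} for $\alpha<1/3$. A 2025 preprint of Du, Li and Ye adds dissipation of the total energy to the latter result.

\nextpar{The strong form of the conjecture}
None of these constructions controls the sign of $\mu$. The \textbf{strong Onsager conjecture} asks for solutions of Onsager's regularity with $\mu\ge0$ and $\mu\ne0$. Bounded solutions with the local energy inequality were found in \cite{DS10}. On $\T^3$, Isett \cite{Is22} reached $\alpha<1/15$ and De Lellis and Kwon \cite{DK} reached $\alpha<1/7$. Giri, Kwon and Novack \cite{GKN} obtained every exponent below $1/3$ on $\T^3$ with regularity measured in $L^3$, by an intermittent construction that gives no H\"older bound. See also the recent account in \cite{MQ}. We know of no published H\"older example on $\T^2$, for any exponent.

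\nextpar{Subsolutions}
A \textbf{strict subsolution} is a smooth triple $(\bar v,\bar p,\bar R)$ on $\T^2\times[0,T]$, with $\bar R$ symmetric and positive definite, such that
\[
\partial_t\bar v+\dv(\bar v\otimes\bar v+\bar R)+\nabla\bar p=0,\qquad\dv\bar v=0.
\]
Its \textbf{energy} is $E(t)=\frac12\int_{\T^2}(|\bar v|^2+\tr\bar R)\,dx$. The subsolutions of \cite{Cho} are those for which $\tr\bar R$ depends on $t$ alone. We call smooth functions $E(t)$ and $\mu(x,t)$ \textbf{compatible} if $\dot E=-\int_{\T^2}\mu\,dx$. This relation is forced by \eqref{balance}. We show that it is the only constraint.

\nextpar{The method}
In a convex integration scheme a fast oscillation $w$ is usually switched on and off by the next Reynolds stress $R$. The work $R:\nabla w$ then has a nonzero average along the streamlines of $w$, of either sign. For $\alpha$ near $1/3$ this term is too large to be left to later stages. We remove it with three devices.

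First, the oscillation is a single wave, present at all times, whose energy evolves as the large scales dictate. To change direction it moves through a family of exact travelling waves that joins one shear flow to another. The family persists under small deformations of the period lattice, so it can be carried by the large-scale flow.

Second, the stress that drives this motion is not unique. We choose it so that its work is a derivative along streamlines. This is an underdetermined linear problem whose adjoint generates an elliptic system. The system degenerates when the flow becomes parallel, and we restore ellipticity by dividing by the size of the non-parallel part.

Third, the stress and the energy current of the previous stage are matched on average in time, by choosing how long the wave stays in each state.

Several ingredients are borrowed. The relaxed system with an energy current comes from \cite{Is22,DK}. Trading a time-oscillating stress for a small velocity correction is the idea of the temporal correctors of \cite{CL} and of the Newton steps of \cite{GR}. The middle of our path consists of the Laplace eigenfunctions used in \cite{Cho}. Its ends are cat's eye bifurcations from shear flows, as in \cite{LL}, and we deform steady flows through their vorticity function, as in \cite{CS}. Solving an underdetermined equation by differentiating its adjoint is a method of Gromov \cite[\S2.3.8]{Gro}. The rigidity of our adjoint system is akin to that in \cite{EHSX}.

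\subsection{Statement of results}

\begin{theorem}[h-principle]\label{main}
Let $(\bar v,\bar p,\bar R)$ be a strict subsolution with energy $E$, and let $\mu\in C^\infty(\T^2\times[0,T])$ be compatible with $E$. Let $0<\alpha<1/3$ and $\sigma>0$. Then there is a weak solution $v\in C^\alpha(\T^2\times[0,T])$, $p\in C^0(\T^2\times[0,T])$ of \eqref{euler} such that:
\begin{enumerate}
\item the balance \eqref{balance} holds with the given $\mu$, and $\frac12\int_{\T^2}|v|^2\,dx=E(t)$ for all $t$;
\item $\displaystyle\sup_{t}\big(\|v-\bar v\|_{H^{-1}}+\|v\otimes v-\bar v\otimes\bar v-\bar R\|_{H^{-1}}\big)<\sigma$.
\end{enumerate}
If two strict subsolutions have the same energy and agree on $[0,t_1]$, and $t_0<t_1$, then the two solutions can be chosen to agree on $[0,t_0]$.
\end{theorem}

\begin{corollary}[Strong Onsager theorem]\label{cor:onsager}
Let $\alpha<1/3$ and let $E$ be smooth, positive and non-increasing. There is a solution $v\in C^\alpha(\T^2\times[0,T])$ of \eqref{euler} with kinetic energy $E$ that satisfies the local energy inequality.
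\end{corollary}

\begin{corollary}[Non-uniqueness]\label{cor:nonunique}
Let $\alpha<1/3$ and $T>0$. For an $L^2$-dense set of divergence-free initial data, \eqref{euler} has more than one solution in $C^\alpha(\T^2\times[0,T])$ with $\mu=0$.
\end{corollary}

\noindent\textbf{Remark}\quad
By \cite{CET}, Theorem \ref{main} and Corollary \ref{cor:onsager} are false for $\alpha>1/3$. Adding dummy variables extends Corollary \ref{cor:onsager} to $\T^d$ for all $d\ge2$. We do not treat $\alpha=1/3$, and we do not claim that our solutions are vanishing viscosity limits.

\section{Proof of Theorem \ref{main}}

\subsection{Notation}

We write $\nabla^\perp=(-\partial_2,\partial_1)$, $\curl=\nabla^\perp\cdot$, $(\nabla v)_{ij}=\partial_jv_i$ and $D=\partial_t+v\cdot\nabla$. The divergence of a matrix is taken row by row. \emph{Gevrey} always means Gevrey of order $2$. The facts we need about this class are in the Appendix.

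\nextpar{States}
Let $(E,\mu)$ be compatible. A \textbf{state} for $(E,\mu)$ is a smooth quadruple $(v,p,R,\varphi)$, with $\dv v=0$, $R$ symmetric and $\varphi$ a vector field, such that, with $e=\frac12\tr R$,
\begin{align}
\partial_tv+\dv(v\otimes v+R)+\nabla p&=0,\label{s1}\\
De+R:\nabla v+\dv\varphi&=-\mu,\label{s2}\\
\textstyle\int(\frac12|v|^2+e)\,dx&=E.\label{s3}
\end{align}
Given \eqref{s1}, equation \eqref{s2} is equivalent to
\begin{equation}\label{s4}
\partial_t\big(\tfrac12|v|^2+e\big)+\dv\big((\tfrac12|v|^2+e+p)v+Rv+\varphi\big)=-\mu.
\end{equation}

\nextpar{The operator $\cR$}
For a scalar $f$ of zero mean put $\cR f=\nabla\Delta^{-1}f$. For a vector field $f$ of zero mean put $\cR f=\nabla u+\nabla u^\top-(\dv u)\Id$, where $u=\Delta^{-1}f$. This matrix is symmetric and trace-free. In both cases $\dv\cR f=f$.

\begin{lemma}\label{fix}
Let $(v,p,R,\varphi)$ be smooth, with $\dv v=0$ and $\int v\,dx$ constant. Let $r_1,r_2,r_3$ be the left sides minus the right sides of \eqref{s1}--\eqref{s3}, and put
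\[
R^c=-\cR r_1-\frac{r_3}{|\T^2|}\Id,\qquad \varphi^c=-\cR\Big(r_2-\frac{\dot r_3}{|\T^2|}+R^c:\nabla v\Big).
\]
Then $(v,p,R+R^c,\varphi+\varphi^c)$ is a state for $(E,\mu)$.
\end{lemma}

\begin{proof}
The field $r_1$ has zero mean, so adding $R^c$ gives \eqref{s1} and \eqref{s3}. The error left in \eqref{s2}, and hence in \eqref{s4}, is the argument of $\cR$ in $\varphi^c$. It has zero mean by \eqref{s3} and compatibility.
\end{proof}

\nextpar{Norms}
For a length $\ell$ and a time $\ft$ set
\[
\|f\|_{v,\ell,\ft}=\sup_{k,\beta}\ \sup_{x,t}\ \frac{\ft^k\ell^{|\beta|}\,|D^k\nabla^\beta f|}{(k+|\beta|)!^2}.
\]
Let $r_0\in(0,1/2)$ be the absolute constant fixed in Section \ref{sec:geom}. A state has \textbf{size} $(a,\ell,\delta)$ if $\int v\,dx=0$ and, in the norm above with $\ft=a\ell\delta^{-1/2}$,
\begin{equation}\label{size}
\|\nabla v\|\le\ft^{-1},\qquad\|R-\delta\,\Id\|\le r_0\delta,\qquad\|\varphi\|\le r_0\delta^{3/2},\qquad\|\mu\|\le\delta^{3/2}\ell^{-1}.
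\end{equation}

\subsection{The iterative scheme: Propositions \ref{start} and \ref{step}}

The first proposition is qualitative. It reduces a general subsolution to a state with a small, nearly isotropic stress.

\begin{proposition}\label{start}
In the setting of Theorem \ref{main}, let $\eta>0$ and let $\delta>0$ satisfy $\bar R>\delta\,\Id$. There is a state for $(E,\mu)$ with $\int v=\int\bar v$ and
\[
|R-\delta\,\Id|+|\varphi|\le\eta,\qquad \sup_t\big(\|v-\bar v\|_{H^{-1}}+\|v\otimes v+R-\bar v\otimes\bar v-\bar R\|_{H^{-1}}\big)\le\eta.
\]
\end{proposition}

\begin{proposition}\label{step}
There is an absolute constant $M_0$, and for each $\kappa\in(0,1)$ there are $N$ and $a_*>0$, with the following property. Let $(v,p,R,\varphi)$ be a state for $(E,\mu)$ of size $(a,\ell,\delta)$, where
\begin{equation}\label{range}
a\le a_*,\qquad\delta\le1,\qquad a^{6+3/\kappa}\le\ell\le\delta^{3/2}.
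\end{equation}
Put $a_+=a^{1+\kappa}$, $\ell_+=a^{3+5\kappa}\ell$ and $\delta_+=a_+^2\delta$. Let $(E_+,\mu_+)$ be a compatible pair with
\begin{equation}\label{data}
|\partial_{x,t}^\beta\mu_+|\le a^{-\kappa-\kappa|\beta|/2},\qquad|\partial_{x,t}^\beta(\mu_+-\mu)|+|\partial_{x,t}^\beta(E_+-E)|\le a^{N-\kappa|\beta|/2}
\end{equation}
for all $\beta$. Then there is a state $(v_+,p_+,R_+,\varphi_+)$ for $(E_+,\mu_+)$ of size $(a_+,\ell_+,\delta_+)$ with
\begin{equation}\label{incr}
|v_+-v|\le M_0\delta^{1/2},\qquad|\nabla_{x,t}(v_+-v)|\le(2+|v_+|)\frac{\delta^{1/2}}{\ell_+},\qquad|p_+-p|\le a^{-\kappa}\delta.
\end{equation}
\end{proposition}

\noindent\textbf{Remark}\quad
The new parameters again satisfy \eqref{range}. Both constructions are \emph{local in time}: once the numerical parameters are chosen, inputs that agree on a time interval give outputs that agree on that interval.

\subsection{Proof of Theorem \ref{main}}

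We assume the two propositions. By a Galilean transformation we may take $\int\bar v\,dx=0$.

\nextpar{Setting parameters}
Choose $\kappa\in(0,1)$ with $\alpha(3+5\kappa)<1$. Choose $\delta_0$ small and then $a_0$ much smaller. Put $\ell_0=a_0$ and define $(a_q,\ell_q,\delta_q)$ by the rule of Proposition \ref{step}.

Extend $\mu$ to a smooth function with compact support in $\T^2\times\R$, and extend $E$ compatibly. Fix a smooth even function on $\R^3$ that is supported in the unit ball and equals $1$ near $0$. Let $(E_q,\mu_q)$ be obtained by applying this Fourier multiplier, dilated to the ball of radius $a_q^{-\kappa/4}$. These pairs are compatible, and they differ from $(E,\mu)$ by less than any fixed power of $a_q$. By Bernstein's inequality, \eqref{data} holds at every stage if $a_0$ is small.

\nextpar{The iterates}
Apply Proposition \ref{start} with $\delta=\delta_0$ and $\eta\ll r_0\delta_0^{3/2}$. Extend the resulting fields smoothly in time, keeping $v$ divergence-free with zero mean. Convolve them with a compactly supported Gevrey kernel at a small scale that does not depend on $a_0$. Then apply Lemma \ref{fix} with $(E_0,\mu_0)$.

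The last two operations change the fields by an arbitrarily small amount in $C^0$. They produce a state $(v_0,p_0,R_0,\varphi_0)$ whose components, and $\mu_0$, satisfy $|\partial_{x,t}^\beta f|\le C(Ca_0^{-\kappa/4})^{|\beta|}|\beta|!^2$. Here $C$ and $v_0$ do not depend on $a_0$. Since $\ell_0,\ft_0\le a_0$, this state has size $(a_0,\ell_0,\delta_0)$ when $a_0$ is small. Proposition \ref{step} now yields states $(v_q,p_q,R_q,\varphi_q)$ for $(E_q,\mu_q)$.

\nextpar{Convergence}
By \eqref{incr}, $v_q$ and $p_q$ converge uniformly. Also $R_q,\varphi_q\to0$ uniformly. Passing to the limit in \eqref{s1}, \eqref{s3} and \eqref{s4} gives \eqref{euler} and part (1). With $P_q=a_0a_1\cdots a_q$ we have $\delta_q^{1/2}=\delta_0^{1/2}a_0^{-1}P_q$ and $\ell_{q+1}=a_0P_q^{3+5\kappa}$. Interpolation in \eqref{incr} gives
\[
\|v_{q+1}-v_q\|_{C^\alpha(\T^2\times[0,T])}\le CP_q^{1-\alpha(3+5\kappa)},
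\]
which is summable.

\nextpar{The $H^{-1}$ estimate}
We have $|v-v_0|\le2M_0\delta_0^{1/2}$ and $\|v_0\|_{L^2}^2\le2E$. So $v-v_0$ and $v\otimes v-v_0\otimes v_0-R_0$ are $O(\delta_0^{1/2})$ in $L^2$, with a constant depending only on $\max E$. Part (2) follows for small $\delta_0$.

For two subsolutions we use the same parameters throughout. The only operation that is not local in time is the convolution of the first state, and we perform it at a scale less than $t_1-t_0$. \qed

\subsection{Proof of Corollaries \ref{cor:onsager} and \ref{cor:nonunique}}

For Corollary \ref{cor:onsager} take $\bar v=0$, $\bar p=0$, $\bar R=|\T^2|^{-1}E\,\Id$ and $\mu=-|\T^2|^{-1}\dot E$.

For Corollary \ref{cor:nonunique}, let $\bar v$ be the global smooth solution with a given smooth datum $u_0$. Put $\bar R=\delta\,\Id$ and $\mu=0$. Add to $\bar v$ the field $\eta\,h(t)(\sin x_2,0)$, where $h$ is smooth, vanishes on $[0,T/2]$ and has $h(T)=1$. For small $\eta$, Lemma \ref{fix} turns this into a second strict subsolution with the same energy, which agrees with the first on $[0,T/2]$. For $\sigma\ll\eta$, Theorem \ref{main} gives two different solutions with a common datum $v(0)$. Finally
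\[
\|v(0)-u_0\|_{L^2}^2=2\delta|\T^2|-2\int(v(0)-u_0)\cdot u_0\,dx,
\]
which is small when $\delta$ and $\sigma$ are. \qed

\section{Construction of the iterates}

\subsection{A path of travelling waves}

Let $\Theta=(\R/2\pi\Z)\times(\R/4\pi\Z)$, with variables $(\theta,\theta')$ and mean $\av\cdot$. Parity refers to the map $(\theta,\theta')\mapsto(-\theta,-\theta')$. For a pair $K=(k,k')$ of independent vectors in $\R^2$ put
\[
\partial=k\,\partial_\theta+k'\partial_{\theta'}.
\]
Until the end of Section \ref{sec:flux}, the operators $\dv$, $\Delta$ and $\cR$ are formed with $\partial$. A \textbf{travelling wave} is a pair $(\psi,C)$, where $\psi$ is an odd function on $\Theta$ and $C\in\R^2$, such that $W=\partial^\perp\psi$ solves
\begin{equation}\label{tw}
(W-C)\cdot\partial W+\partial\Pi=0
\end{equation}
for some $\Pi$ with $\av\Pi=0$. Equivalently, $(W-C)\cdot\partial\Delta\psi=0$.

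\begin{proposition}\label{path}
There is an odd $2\pi$-periodic Gevrey function $\psi_*$, with $\av{(\psi_*')^2}=1$ and $\av{(\psi_*')^3}\ne0$, for which the following holds. Let $K_0$ be a pair of unit vectors with scalar product $1/4$. For $s\in[0,1]$ and $K$ near $K_0$ there are travelling waves $(\psi,C)$, Gevrey in all variables, with $\av{|W|^2}=1$ and these properties.
\begin{enumerate}
\item For $s$ near $0$, $\psi=\psi_*(\theta)/|k|$ and $C=0$. For $s$ near $1$, $\psi=\psi_*(\theta')/|k'|$ and $C=0$.
\item Let $B$ be a trace-free matrix, and let $f$ be one of the fields
\[
f_0=\partial_sW,\qquad f_B=BW-d_KW[B^\top k,B^\top k']-\av{W\cdot BW}W.
\]
There are a symmetric matrix field $S$ and a function $\varpi$, both odd and Gevrey in all variables, with
\begin{equation}\label{cell}
\dv S+\partial\varpi=-f,\qquad(W-C)\cdot\partial\big(\tfrac12\tr S\big)+S:\partial W=0.
\end{equation}
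We call them $(S_0,\varpi_0)$ and $(S_B,\varpi_B)$. The latter pair is linear in $B$, and $S=0$ for $s$ near $0$ and $1$.
\end{enumerate}
\end{proposition}

We build the waves in this section and prove (2) in the next. Families of solutions will be continued and joined as follows.

\begin{lemma}\label{cont}
Let $\mathcal G(\mathsf x,r,\mathsf p)$ be a Gevrey map between Hilbert spaces, depending on $r\in[0,1]$ and on a finite-dimensional parameter $\mathsf p$. Let $\tilde{\mathsf x}(r,\mathsf p)$ be Gevrey. Suppose that $\mathcal G=0$ and that $\mathcal A_r=d_{\mathsf x}\mathcal G$ is onto at the points $(\tilde{\mathsf x}(r,0),r,0)$. Then for small $\mathsf p$ there is a Gevrey solution $\mathsf x(r,\mathsf p)$ of $\mathcal G=0$, which equals $\tilde{\mathsf x}$ wherever $\tilde{\mathsf x}$ is already a solution.
\end{lemma}

\begin{proof}
Put $\mathsf x=\tilde{\mathsf x}+\mathcal A_r^*h$. Since $\mathcal A_r\mathcal A_r^*$ is invertible, the implicit function theorem gives a unique small $h$.
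\end{proof}

In particular, suppose that two families of solutions, indexed by $\mathsf p$, meet at $\mathsf p=0$ in a point where the differential is onto. Then they can be \emph{joined} by a path of such families: take for $\tilde{\mathsf x}$ their linear interpolation.

\nextpar{Step 1. Shear profiles}
Let $h\ge0$ be a nonzero even $\pi$-periodic Gevrey function that vanishes near $\pi/2$. Let $b=b_0+b_1$, where $b_0,b_1$ are Gevrey with compact support, $b_0$ is even and equal to $1$ near $0$, and $b_1\ge0$ is nonzero and supported in $(0,\infty)$. For small $\eta$, let $g_\eta$ be the even $2\pi$-periodic function with
\[
g_\eta(\tfrac\pi2+z)=-b(z/\eta)(z-\sin z),\qquad|z|\le\tfrac\pi2.
\]
Consider the profiles
\begin{equation}\label{profile}
U(y)=\cos y+r\big(g_\eta(y)+\eta'h(y)\cos2y\big)+d\,h(y)\cos y-c.
\end{equation}
Here $r\in[0,1]$, the numbers $\eta',d,c$ are small, and $c=0$ unless $r=1$. Each $U$ is even and has two simple zeros per period. Near each zero it is analytic and odd about that zero, and for $r=1$ it is linear there. So $Q=U''/U$ is Gevrey. For $c=0$, the function $Q+1$ is small in $L^2$.

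Let $\Lambda$ be the lowest eigenvalue of $-(\partial_y+i/4)^2+Q+15/16$ on $2\pi$-periodic functions. It is simple. Let $\hat u$ be the eigenfunction of mean $1$, so that $\hat u(-y)=\overline{\hat u(y)}$. For $U=\cos y$ we have $\Lambda=0$ and $\hat u=1$. In general $\hat u$ is close to $1$ in $H^2$, hence in $C^1$.

We claim that, for $\eta'$ small and then $\eta$ small, there is a Gevrey function $d(r)$ with $d(0)=0$ such that, at $d=d(r)$ and $c=0$,
\begin{equation}\label{tuned}
\Lambda=0\ \text{ and }\ \partial_d\Lambda\ne0\quad(0\le r\le1),\qquad\partial_c\Lambda\ne0\ \text{ and }\ \av{(U-\av U)^3}\ne0\quad(r=1).
\end{equation}

At $U=\cos y$, a variation $\dot U$ supported away from the zeros changes $\Lambda$ by $\av{(\dot U''+\dot U)\sec y}=2\av{\dot U\sec^3y}$. It changes the third moment by $\frac32\av{\dot U\cos2y}$. For $\dot U=h\cos y$ the first number is positive and the second is zero. For $\dot U=h\cos2y$ the first is zero and the second is positive. The effect of $g_\eta$ on $Q$ tends to $0$ in $L^2$ as $\eta\to0$. This gives $d(r)$ and all of \eqref{tuned} except $\partial_c\Lambda\ne0$.

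For $r=1$, the derivative $\partial_c\Lambda$ is a positive multiple of $\int Q|\hat u|^2/U\,dy$. For $|z|\le C\eta$ we have
\[
Q(\tfrac\pi2+z)=-1+q(z/\eta)+O(z^2),\qquad U(\tfrac\pi2+z)=-z+O(z^3),\qquad q(z)=\frac{(z^3b(z))''}{6z}.
\]
Let $\eta\to0$ and then $\eta'\to0$. The integral tends to
\[
-\,\mathrm{p.v.}\!\int_{-\pi}^{\pi}\sec y\,dy-2\,\mathrm{p.v.}\!\int\frac{q(z)}z\,dz=-2\int_0^\infty\frac{b_1(z)}z\,dz\ne0.
\]
Here $b_0$ drops out by parity, and we integrated by parts twice. This proves \eqref{tuned}. We let $\psi_*$ be the odd primitive of $U-\av U$ at $r=1$, normalized so that $\av{(\psi_*')^2}=1$.

\nextpar{Step 2. Waves close to a shear flow}
Rescale so that $|k|=1$, and use Cartesian coordinates $x$ along $k^\perp$ and $y$ along $k$. Then $\theta=y$, $\theta'=\nu x+\beta y$ and $\partial^\perp\psi=(\psi_y,-\psi_x)$. At $K_0$ we have $\beta=1/4$ and $\nu^2=15/16$.

Let $\psi_0=\int_0^yU$. Near every $y$, the function $U'$ is a Gevrey function $F_y$ of $\psi_0$. This is clear where $U\ne0$. Near a zero $y_0$, both $U'$ and $\psi_0$ are analytic functions of $(y-y_0)^2$, and the second of these is invertible. Thus $\mathcal N(y,u)=F_y(\psi_0(y)+u)$ is defined for small $|u|$ and is Gevrey, also in the parameters of \eqref{profile}. It satisfies
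\[
\mathcal N(y,0)=U',\qquad\partial_u\mathcal N(y,0)=Q,\qquad\mathcal N(-y,-u)=-\mathcal N(y,u).
\]
For $\lambda\in\R$ and odd $u\in H^2$, $2\pi$-periodic in both $\theta$ and $\theta'$, consider
\begin{equation}\label{bif}
\Delta u-\frac{\mathcal N(y,\gamma u)-\mathcal N(y,0)}\gamma-\lambda\,\mathcal N(y,\gamma u)=0,\qquad\av{u\sin\theta}=0.
\end{equation}
For a solution, $\Psi=\psi_0+\gamma u$ satisfies $\Delta\Psi=(1+\gamma\lambda)F_y(\Psi)$, which is locally a function of $\Psi$. So $\psi=\Psi-\av Uy$ and $C=(-\av U,0)$ form a travelling wave, and $W-C=\partial^\perp\Psi$.

The parameter is $\mathsf p=(\gamma,K-K_0)$. At $\mathsf p=0$ we have the solutions
\begin{equation}\label{u0}
u_0=\operatorname{Im}\big(\hat u(y)e^{i\theta'}\big),\qquad\lambda=0,\qquad d=d(r),\qquad c=0.
\end{equation}
The differential of \eqref{bif} in $(u,\lambda)$ there is
\begin{equation}\label{lin}
(u,\lambda)\mapsto\big(\Delta u-Qu-\lambda U',\ \av{u\sin\theta}\big).
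\end{equation}
For $U=\cos y$, its kernel and cokernel are spanned by $(\sin\theta',0)$. For our profiles, \eqref{lin} is a small perturbation of that operator. So it is injective when $u$ is restricted to functions of $y$, and its cokernel is spanned by $(u_0,0)$. By \eqref{tuned}, the differential becomes onto when $d$ is added to the unknowns, or, for $r=1$, when $c$ is added. Lemma \ref{cont} gives three families:
\begin{itemize}
\item[(A)] one with $r=1$, $d=d(1)$ and unknowns $(u,\lambda,c)$;
\item[(B)] one with $r\in[0,1]$, $c=0$ and unknowns $(u,\lambda,d)$;
\item[(AB)] one with $r=1$ and unknowns $(u,\lambda,c,d)$ that joins (A) to (B).
\end{itemize}
For (A) and (B) we take $\tilde{\mathsf x}$ to be \eqref{u0}.

In (A) the function $U-\av U$ does not depend on $\mathsf p$. This is the purpose of the parameter $c$: it compensates for a change of $K$ without changing the shear flow. Moreover, at $\gamma=0$ equation \eqref{bif} is linear, so by the injectivity just noted
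\begin{equation}\label{xmean}
\text{in family (A), at $\gamma=0$, the mean of $u$ in $\theta'$ vanishes for all $K$.}
\end{equation}

At $r=0$ we have $U(y+\pi)=-U(y)$. Hence $C=0$, and the $F_y$ are restrictions of one odd function $F^d$, with $F^0(\psi)=-\psi$. For $r=0$ and $K=K_0$, \eqref{u0} solves \eqref{bif} for every $\gamma$. So family (B) ends at $\psi=\sin\theta+\gamma\sin\theta'$. We fix a small value $\gamma_0>0$.

\nextpar{Step 3. Exchanging the two modes}
We want to pass from $\sin\theta+\gamma_0\sin\theta'$ to $\gamma_0\sin\theta+\sin\theta'$. When the two amplitudes are equal, a symmetry obstructs continuation in $K$. A third mode breaks this symmetry.

Put $\theta''=\theta'/2-\theta$. At $K_0$, the frequency $mk+nk'/2$ has length one exactly when $4m^2+mn+n^2=4$. So the odd kernel of $\Delta+1$ on $\Theta$ is spanned by $\sin\theta$, $\sin\theta'$ and $\sin\theta''$. Let
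\[
\psi_A=A_1\sin\theta+A_2\sin\theta'+A_3\sin\theta''.
\]
Let $(A_1,A_2)$ run along the segment from $(1,\gamma_0)$ to $(\gamma_0,1)$. Let $A_3$ be a Gevrey function on the segment with $0\le A_3\ll\gamma_0$, zero near the ends and positive at the midpoint. We continue $\psi_A$ in $K$ as a solution of
\begin{equation}\label{poly}
\Delta\psi+\psi=\sum_{n=1}^5c_n\psi^{2n-1}.
\end{equation}
Write $\psi=u+A_3\tilde u$, where $u$ is invariant and $\tilde u$ changes sign under $\theta'\mapsto\theta'+2\pi$. Split \eqref{poly} in the same way, and divide the second part by $A_3$. This is a polynomial system for $(u,\tilde u,c_1,\dots,c_5)$.

The moments $m_n=\av{\psi_A^{2n}}$ are polynomials in $q_i=A_i^2$. The components of the $c_n$-derivative of the system along the three sines are
\[
-\tfrac1n\big(A_1\partial_{q_1}m_n,\ A_2\partial_{q_2}m_n,\ \partial_{q_3}m_n\big).
\]
So the differential is onto if the vectors $\nabla_qm_1,\dots,\nabla_qm_5$ span $\R^3$.

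The integer relations among the three angles are the multiples of $2\theta-\theta'+2\theta''=0$. Only even multiples contribute to even moments. Hence $m_1,\dots,m_4$ are the same as for independent angles, and $m_5$ is a symmetric polynomial plus a nonzero multiple of $q_1^2q_2q_3^2$. The cumulants of $\sin\theta$ of orders $2,4,6$ are $\frac12,-\frac38,\frac54$. So the gradients of $m_1,m_2,m_3$ span the same space as those of $\sum q_i$, $\sum q_i^2$, $\sum q_i^3$. This space is $\R^3$ when the $q_i$ are distinct, which is the case except at the midpoint. There it is the plane orthogonal to $(1,-1,0)$, and $(\partial_{q_1}-\partial_{q_2})m_5$ is a nonzero multiple of $q_1^2q_3^2>0$. So Lemma \ref{cont} applies along the whole segment.

At the first endpoint, this family and the end of (B) with $\gamma=\gamma_0$ are $2\pi$-periodic in $\theta'$. Both solve an equation of the form $\Delta\psi=\lambda'F^d(\psi)+\sum c_n\psi^{2n-1}$. On such functions the differential in $(\psi,\lambda',d,c_1,\dots,c_5)$ is onto, because $q_1\ne q_2$. So the two families can be joined. At the other endpoint we do the same, exchanging $(\theta,k)$ and $(\theta',k')$ in Step 2.

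\nextpar{Step 4. The path}
Start from the shear flow, normalized as in Step 2, with $C=0$. Move $C$ along $k^\perp$ to its value in (A) at $\gamma=0$. Follow (A) from $\gamma=0$ to $\gamma_0$. Then follow (AB) and (B) at $\gamma=\gamma_0$, and then the families of Step 3. Finally go through the analogous stages in reverse, ending at the second shear flow.

We use a Gevrey parametrization by $s$ that pauses at the ends and at every junction. We divide $(\psi,C)$ by $\av{|W|^2}^{1/2}$. This gives (1).

\subsection{Stresses that do no net work}\label{sec:flux}

We prove part (2) of Proposition \ref{path}. The problem is linear, so by a partition of unity in $s$ it suffices to solve it on each stage of the path. In the shear stages, $f_0=0$, and $f_B$ is parallel to $k$ and depends only on $\theta$. It is then a gradient, and we take $S=0$.

\nextpar{Reduction to an elliptic system}
Put $Y=W-C=\partial^\perp\Psi$, where $\Psi$ is odd but need not be periodic. Let $G$ be the symmetric part of $\partial W$, and define
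\[
X=Y\cdot\partial,\qquad Pm=\dv\dv(mG)=G:\partial^2m+\Delta W\cdot\partial m.
\]
Both operators annihilate constants. They also annihilate $\Psi$, since $G:\partial^2\Psi=0$ and $\Delta W\cdot\partial\Psi=-X\Delta\Psi=0$.

The field $f$ is even and has zero mean. Also $\av{f\cdot W}=0$, because $\av{|W|^2}=1$. Hence $g=\cR f:\partial W$ is even and has zero mean. Try
\[
S=-\cR f+\partial^2\chi+(e-\tfrac12\Delta\chi)\Id,\qquad\varpi=-e-\tfrac12\Delta\chi.
\]
The first equation in \eqref{cell} holds, and the second becomes
\begin{equation}\label{under}
Xe+G:\partial^2\chi=g.
\end{equation}
A solution may be replaced by its odd part.

Let $\mathcal I$ be the set of operators $L'X+L''P$, where $L',L''$ are differential operators with coefficients Gevrey in all variables. It is closed under commutators with $X$. For $L\in\mathcal I$ and any function $h$, the function $L^*h$ has the form of the left side of \eqref{under}.

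Call a finite list of operators $L_i$ \emph{complete} if
\begin{itemize}
\item each $L_i$ annihilates constants and either preserves or reverses parity;
\item the $L_i$ of highest order have no common real characteristic covector;
\item every smooth even solution of all the equations $L_im=0$ is constant.
\end{itemize}
Then $\sum L_i^*L_i$ is elliptic, and it is invertible on even functions of zero mean. This remains true under small perturbations of the coefficients. Every such function is then of the form $\sum L_i^*h_i$, with Gevrey dependence on all variables. So a complete list in $\mathcal I$ solves \eqref{under}.

\nextpar{The waves of Step 3}
We may take $A_3$ and $K-K_0$ as small as we like. So it suffices to find a complete list for $\Psi=A_1\sin\theta+A_2\sin\theta'$ and $K=K_0$. We use $X$, $\partial_1X$, $\partial_2X$ and the second-order operators $P_0=P$, $P_{j+1}=[X,P_j]$.

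First, $|Y|$ is not constant on any arc of a level set $\{\Psi=h\}$. On such an arc $\omega=A_1\sin\theta$ is not constant, and
\[
|Y|^2=A_1^2+A_2^2-\omega^2-(h-\omega)^2+\tfrac12A_1A_2\cos\theta\cos\theta'.
\]
If this were constant, we would have a polynomial identity
\[
\big(\mathrm{const}+\omega^2+(h-\omega)^2\big)^2=\tfrac14(A_1^2-\omega^2)\big(A_2^2-(h-\omega)^2\big).
\]
Its leading coefficients are $4$ and $\frac14$, so this is impossible.

Where $Y\ne0$, the only common characteristic direction of $\partial_1X$ and $\partial_2X$ is $\partial\Psi$. The principal symbol of $P_j$ in that direction is $\frac12P_j(\Psi^2)=-\frac12X^{j+1}|Y|^2$. By analyticity it is nonzero for some $j$.

Where $Y=0$, the Hessian of $\Psi$ is $\pm A_1k\otimes k\pm A_2k'\otimes k'$. It is invertible and is not a multiple of $\Id$. So $\det\partial Y\ne0$ and $G\ne0$. Suppose that $P_0$ and $P_1$ have a common characteristic covector, and rotate it to $(0,1)$. Then $G_{22}=0$ and $G_{12}\,\partial_1Y_2=0$. Since $G$ is trace-free and nonzero, $\partial_1Y_2=\partial_2Y_2=0$, a contradiction.

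By compactness, finitely many $P_j$ give ellipticity on the whole segment. Finally, suppose $Xm=Pm=0$. Near a point where $Y\ne0$ we have $m=F(\Psi)$ and $0=Pm=-\frac12F''(\Psi)X|Y|^2$, so $F''=0$. These points form a connected set, so $\partial m=\mathrm{const}\cdot\partial\Psi$. If $m$ is even, the constant is zero. The list is complete.

\nextpar{The waves of Step 2}
Here $Y=(U+\gamma u_y,-\gamma u_x)$. Modulo $\gamma$,
\[
X=U\partial_x,\qquad P=U'\partial_x\partial_y+U''\partial_x.
\]
At $\gamma=0$ these operators annihilate every function of $y$. We therefore use operators $L$ with $\gamma L\in\mathcal I$. With $\Omega=U^2+(U')^2>0$ define
\begin{align*}
Z&=\Omega^{-1}\big(U'\partial_yX-UP+(U+U'')X\big),\\
Z_{xy}&=\Omega^{-1}\big(U(\partial_yX-U'Z)+U'(P-U''Z)\big),\\
Z_{xx}&=\Omega^{-1}\big(U\partial_xX+U'[Z_{xy},X]\big).
\end{align*}
They lie in $\mathcal I$ and have order at most two. Modulo $\gamma$ they equal $\partial_x$, $\partial_x\partial_y$ and $\partial_x^2$. Hence
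\[
L_0=\frac{X-UZ}\gamma,\qquad L_1=\frac{\partial_yZ-Z_{xy}}\gamma,\qquad L_2=[X,L_1],\qquad L_3=\frac{\partial_yZ_{xx}-\partial_xZ_{xy}}\gamma
\]
have Gevrey coefficients and order at most three. We claim that $Z,\partial_xZ_{xx},L_0,\dots,L_3$ is a complete list at $\mathsf p=0$, where $u=u_0$.

The coefficient of $\partial_y^2$ in $Z$ is $\gamma\mathsf z$, where $\mathsf z=\Omega^{-1}\partial_x(Uu_y-U'u)$. By \eqref{u0},
\[
Uu_y-U'u=\operatorname{Im}\Big(\big(U(\hat u'+\tfrac i4\hat u)-U'\hat u\big)e^{i\theta'}\Big).
\]
The complex amplitude here is close to $\frac i4U-U'$, so it never vanishes. Thus $\mathsf z$ and $\partial_x\mathsf z$ have no common zero.

The only characteristic direction of $\partial_xZ_{xx}=\partial_x^3$ is $(0,1)$. The coefficient of $\partial_y^3$ is $\mathsf z$ in $L_1$ and $U\partial_x\mathsf z$ in $L_2$. Where $U=0$, the coefficient of $\partial_y^2$ in $[Z_{xy},X]$ is $-\gamma u_{xx}+O(\gamma^2)$. So the coefficient of $\partial_y^3$ in $L_3$ is $-u_{xx}/U'=\partial_x\mathsf z$ there. This proves ellipticity.

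Let $m$ be an even solution. From $Zm=0$ we get $m=m(y)$. By continuity in $\gamma$, the operator $L_0$ annihilates $1$ and $\psi_0$. It has order two, and its coefficient of $\partial_y^2$ is $-U\mathsf z$. So $L_0m=-\mathsf zU^2(m'/U)'$ where $U\ne0$. Hence $m'/U$ is constant between consecutive zeros of $U$. The zeros are simple and $m$ is smooth, so $m'=\mathrm{const}\cdot U$. As $m'$ is odd and $U$ is even, $m'=0$. The claim follows.

We choose $\gamma_0$ and the neighbourhood of $K_0$ so small that the list stays complete. Then \eqref{under} is solvable whenever $g/\gamma$ is Gevrey. This covers the stages with $\gamma=\gamma_0$.

It remains to treat family (A) for $0\le\gamma\le\gamma_0$, where $f_0$ is a multiple of $\partial_\gamma W$. For $f=f_B$ we have $g=0$ at $\gamma=0$, because $\cR f$ is then diagonal. For $f=\partial_\gamma W$, \eqref{xmean} shows that $g|_{\gamma=0}$ has zero mean in $\theta'$. So $g|_{\gamma=0}=\partial_xh$ with $h$ odd. Then $g+Z^*h$ is even, has zero mean and is divisible by $\gamma$. Since $Z\in\mathcal I$, \eqref{under} is again solvable. Proposition \ref{path} is proved. \qed

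\subsection{The Geometric Lemma}\label{sec:geom}

Let $\cos\vartheta=1/4$, so that $\vartheta/\pi$ is irrational. For an integer $n$ put $k_j=(\cos|j|\vartheta,\sin|j|\vartheta)$ for $|j|\le n$, and extend this to a $2n$-periodic sequence $\mathbf k=(k_j)$. Introduce angles $\theta_j\in\R/4\pi\Z$ and a sequence $K=(K_j)$ of vectors near $\mathbf k$.

For $s\in[j,j+1]$ we use the path of Proposition \ref{path} for the pair $(k_j,k_{j+1})$, with variables $(\theta_j,\theta_{j+1})$ and parameters $(s-j,K_j,K_{j+1})$. By (1), the pieces fit together into Gevrey functions of $s\in\R$. Set
\[
M(s,K)=\av{W\otimes W},\qquad\Gamma(s,K)=\av{(\tfrac12|W|^2+\Pi)W}.
\]

\begin{lemma}[Geometric Lemma]\label{geom}
For $n$ large there is a Gevrey function $\mathfrak s(\tau,M_*,\Gamma_*)$, defined for $\tau\in\R$ and $(M_*,\Gamma_*)$ near $(\frac12\Id,0)$ with $M_*$ symmetric of trace $1$, such that $\mathfrak s$ increases with $\tau$, $\mathfrak s|_{\tau=0}=0$, $\mathfrak s|_{\tau+1}=\mathfrak s|_\tau+2n$, and
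\[
\int_0^1(M,\Gamma)(\mathfrak s,\mathbf k)\,d\tau=(M_*,\Gamma_*).
\]
\end{lemma}

\begin{proof}
At $s=j$ we have $(M,\Gamma)=(k_j^\perp\otimes k_j^\perp,\frac12\av{(\psi_*')^3}k_j^\perp)$. A nonzero trigonometric polynomial of zero mean changes sign, and the directions $j\vartheta$ are dense. So for large $n$ the point $(\frac12\Id,0)$ is interior to the convex hull of the loop $(M,\Gamma)(\cdot,\mathbf k)$, in the four-dimensional affine space $\{\tr M=1\}$.

Averages of the loop against positive periodic Gevrey probability densities are dense in this hull. Choose five such densities whose averages span a simplex with $(\frac12\Id,0)$ in its interior. Affine interpolation gives a density $\varrho$ with average $(M_*,\Gamma_*)$. Define $\mathfrak s$ by $\tau=\int_0^{\mathfrak s}\varrho$.
\end{proof}

We fix $n$. We choose $r_0$ so that $(R/\tr R,\ \varphi/(\tr R)^{3/2})$ lies in a compact subset of the domain of $\mathfrak s$ whenever $|R-\Id|\le2r_0$ and $|\varphi|\le2r_0$.

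\subsection{Symbols and averaging}\label{sec:symbols}

Suppose phases $\rho\Phi_j(x,t)$ are given. A \textbf{symbol} is a function $F(x,t,\theta)$ that is periodic in the angles $\theta_j$. Its \textbf{realization} $F^*$ is obtained by setting $\theta_j=\rho\Phi_j$. Derivatives of $F^*$ are realizations of \emph{total derivatives} of $F$, which we mark with a tilde:
\[
\tn=\nabla+\rho\,\partial,\qquad\partial=\sum_j\nabla\Phi_j\,\partial_{\theta_j},\qquad\widetilde\partial_t=\partial_t+\rho\sum_j(\partial_t\Phi_j)\,\partial_{\theta_j}.
\]
The mean $\av\cdot$ in $\theta$ turns total derivatives into ordinary ones.

In our applications $\partial$ is elliptic on the Fourier modes that occur. Let $\cR_0$ be the operator $\cR$ formed with $\partial$. For $\av F=0$ put
\begin{equation}\label{param}
\widetilde\cR F=\rho^{-1}\cR_0\sum_{i<N}(-\rho^{-1}\dv\cR_0)^iF,\qquad\text{so that}\quad\tdv\widetilde\cR F=F-(-\rho^{-1}\dv\cR_0)^NF.
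\end{equation}
In particular, for any symbol, $\int F^*dx$ and $\int\av F\,dx$ differ by a term of order $\rho^{-N}$.

\begin{lemma}[Averaging]\label{avg}
Let $(V,P,\Sigma,J)$ solve \eqref{s1} and \eqref{s2}, with $\dv V=0$, and put $\widetilde D=\widetilde\partial_t+V\cdot\tn$. Let $w,\pi,R'$ be symbols with $\av w=0$, $\tdv w=0$, $\av{w\otimes w+R'}=\Sigma$ and
\begin{equation}\label{fluct}
\widetilde Dw+w\cdot\nabla V+\tdv(w\otimes w+R'-\Sigma)+\tn\pi=0.
\end{equation}
With $e'=\frac12\tr R'$ define
\[
\cE=(\widetilde D+w\cdot\tn)e'+R':\tn(V+w)+\mu,\qquad J_w=\av{(\tfrac12|w|^2+e'+\pi)w+R'w}.
\]
Then $\av\cE=\dv(J_w-J)$. Consequently, up to the remainder in \eqref{param}, the realization of
\begin{equation}\label{newstate}
\big(V+w,\ P+\pi,\ R',\ \varphi'\big),\qquad\varphi'=J-J_w-\widetilde\cR(\cE-\av\cE),
\end{equation}
solves \eqref{s1} and \eqref{s2}.
\end{lemma}

\begin{proof}
Multiply \eqref{fluct} by $w$ and average:
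\[
(\partial_t+V\cdot\nabla)\av{\tfrac12|w|^2}+\av{w\otimes w}:\nabla V+\dv\av{(\tfrac12|w|^2+\pi)w+R'w}=\av{R':\tn w}.
\]
Therefore $\av\cE=(\partial_t+V\cdot\nabla)\frac12\tr\Sigma+\Sigma:\nabla V+\dv J_w+\mu=\dv(J_w-J)$. For the new quadruple, \eqref{s1} is the old equation plus \eqref{fluct}, and \eqref{s2} reads $\cE+\tdv\varphi'=0$.
\end{proof}

If the hypotheses hold with errors, the same computation gives the conclusions with errors that are linear in those and their derivatives.

\subsection{The maps $z$, $w$, $\pi$ and $R_1$}\label{sec:maps}

Take a state as in Proposition \ref{step}, and rescale space and time so that $\ell=\ft=1$. The torus now has side $2\pi L$ with $1\le L\le a^{-6-3/\kappa}$, and $\delta$ becomes $a^2$. Set
\[
\eps=a^\kappa,\qquad\rho=a^{-3}\eps^{-4}.
\]
In these units
\begin{equation}\label{newunits}
\delta_+=a^4\eps^2,\qquad\ell_+=\frac\eps\rho,\qquad\ft_+=\frac\eps{a\rho}.
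\end{equation}

We write $f\prec h$ if $\|f\|_{v,1/\mathsf M,1/\mathsf M}\le\mathsf Mh$, where $\mathsf M$ is a power of $\log(1/a)$ whose exponent depends only on $\kappa$ and $N$. If $f$ also depends on the angles, or on the variable $\tau$ below, derivatives in those variables are included in $\nabla^\beta$. By \eqref{size},
\[
\nabla v\prec1,\qquad R\prec a^2,\qquad\varphi\prec a^3,\qquad\mu\prec a^3.
\]
A term is \textbf{negligible} if it is $\prec a^{cN-C}$, where $c,C>0$ depend only on $\kappa$. Constant multiples of $\Id$ drop out of \eqref{s1} and \eqref{s2}. We therefore work with $\hat R=R-\delta_+\Id$ and restore the constant at the end.

\nextpar{The fast time}
We introduce a variable $\tau$, which will finally be set equal to $t/\eps$. Thus $\partial_t$ is replaced by $\partial_t+\eps^{-1}\partial_\tau$. For $1$-periodic functions of $\tau$, an overline denotes the mean.

The construction depends on unknown fields $\Xi=(\Xi_1,\dots,\Xi_5)$, periodic in $x$. The scalars $\Xi_1,\Xi_5$ are $1$-periodic in $\tau$ with zero mean. The symmetric matrix $\Xi_3$ and the vector $\Xi_4$ do not depend on $\tau$. The scalars $\Xi_{2,j}$, $0\le j<2n$, are defined for $|\tau|\le2$. Let $\tilde k_j$ be a point of $\frac2{\rho L}\Z^2$ nearest to $k_j$, and set
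\begin{gather*}
\zeta=a^2\sqrt\eps\,\Xi_1,\qquad z=\nabla^\perp\zeta,\qquad V=v+z,\qquad\cD=D+\eps^{-1}\partial_\tau+z\cdot\nabla,\\
\Phi_j=\Phi_j^0+\sqrt\eps\,\Xi_{2,j},\qquad\Phi_j^0=\sum_{i=0}^N\frac{(-\eps\tau)^i}{i!}D^i(\tilde k_j\cdot x),\\
R^\flat=\hat R+a^2\Xi_3,\qquad\varphi^\flat=\varphi+a^3\Xi_4,\qquad A=\big(\tr R^\flat+a^2\sqrt\eps\,\Xi_5\big)^{1/2},\\
s=\mathfrak s\big(\tau,\ R^\flat/\tr R^\flat,\ \varphi^\flat/(\tr R^\flat)^{3/2}\big).
\end{gather*}
Extend the phases by $\Phi_{j+2n}(\tau)=\Phi_j(\tau-1)$. By Lemma \ref{calc}, $\nabla D^iv\prec1$ and $v\prec L$. So $\nabla\Phi_j^0-k_j\prec\eps$, and $(D+\eps^{-1}\partial_\tau)\Phi_j^0$ is negligible.

\nextpar{The oscillation}
Evaluate the functions of Section \ref{sec:geom} at this $s$, at $K=(\nabla\Phi_j)$ and at $B=\nabla V$. With the phases $\rho\Phi_j$ define
\begin{gather*}
w=\rho^{-1}\tn^\perp(A\psi)=w_o+w_c,\qquad w_o=AW,\qquad w_c=\rho^{-1}\nabla^\perp(A\psi),\qquad c=AC,\\
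R_1=\rho^{-1}A\big((\cD s)S_0+S_B\big),\qquad\pi=A^2\Pi+\pi_1,\qquad\pi_1=\rho^{-1}A\big((\cD s)\varpi_0+\varpi_B\big).
\end{gather*}
The symbols $w,R_1,\pi$ have zero mean in $\theta$. Near each point they depend on at most two consecutive angles, so $\partial$ is elliptic. Their realizations are periodic in $x$ by the choice of $\tilde k_j$. With $e_1=\frac12\tr R_1$ put
\begin{gather*}
\Sigma=\av{w\otimes w},\qquad J=\av{(\tfrac12|w|^2+e_1+\pi)w+R_1w},\\
H=z\otimes z+\Sigma-\hat R-2\zeta\nabla^\perp v,\qquad\tilde p=-\Delta^{-1}\dv\dv H.
\end{gather*}
Here the rows of $\nabla^\perp v$ are the $\nabla^\perp v_i$. These four fields and $c$ are $1$-periodic in $\tau$.

\section{Proof of Proposition \ref{step}}

\subsection{The equations for the mean fields}

\begin{lemma}\label{mean}
There is $\Xi\prec\sqrt\eps$ such that, up to negligible errors,
\begin{align}
\eps^{-1}\partial_\tau\zeta+D\zeta+\Delta^{-1}\curl\dv H&=0,\label{m1}\\
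\cD\Phi_j+c\cdot\nabla\Phi_j&=0,\label{m2}\\
\overline{z\otimes z+\Sigma}&=\hat R,\label{m3}\\
\overline J+J_z&=\varphi,\label{m4}\\
\tfrac12\cD\tr\Sigma+\Sigma:\nabla V+\dv J&=-\mu,\label{m5}
\end{align}
where $J_z=\overline{(\frac12|z|^2+\frac12\tr\Sigma+\tilde p)z+\Sigma z}$. In particular $(V,p+\tilde p,\Sigma,J)$ solves \eqref{s1} and \eqref{s2} up to negligible errors.
\end{lemma}

\begin{proof}
Call an expression in $\Xi$ \emph{regular} if it is built in a fixed number of steps from $\Xi$ and given fields $\prec1$, using sums, products, Gevrey functions on compact subsets of their domains, the operators $D$, $\nabla$, $\partial_\tau$ and $\nabla^2\Delta^{-1}$, and integrals in $\tau$ or $\theta$. For $\Xi\prec\sqrt\eps$ and $a$ small, the arguments of all the nonlinear functions in Section \ref{sec:maps} stay in such compact sets. By Lemma \ref{calc} and Taylor's formula, a regular expression $\mathcal F$ satisfies
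\begin{equation}\label{lip}
\mathcal F(\Xi)\prec1,\qquad\mathcal F(\Xi)-\mathcal F(\Xi')\prec h\qquad\text{if }\ \Xi,\Xi'\prec\sqrt\eps\ \text{ and }\ \Xi-\Xi'\prec h.
\end{equation}
We write $[\cdots]$ for an unspecified regular expression. The definitions give
\begin{equation}\label{expand}
\Sigma=A^2M(s,K)+\frac{a^2}\rho[\cdots],\qquad J=A^3\Gamma(s,K)+\frac{a^2}{\eps\rho}[\cdots],\qquad K=\mathbf k+\sqrt\eps\,[\cdots].
\end{equation}
Note that $a^2/(\eps\rho)=a^5\eps^3$. Lemma \ref{geom} and Taylor's formula then give
\begin{equation}\label{expand2}
\overline{z\otimes z+\Sigma}=R^\flat+a^2\sqrt\eps\,[\cdots],\qquad\overline J+J_z=\varphi^\flat+a^3\sqrt\eps\,[\cdots].
\end{equation}

Let $If$ be the primitive in $\tau$ of $f-\overline f$ with zero mean. Consider the system
\begin{align*}
a^2\sqrt\eps\,\Xi_1&=-\eps I\big(D\zeta+\Delta^{-1}\curl\dv H\big),\\
\sqrt\eps\,\Xi_{2,j}&=-\eps\int_0^\tau\big(\sqrt\eps\,D\Xi_{2,j}+(z+c)\cdot\nabla\Phi_j\big)\,d\tau',\\
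a^2\Xi_3&=R^\flat-\overline{z\otimes z+\Sigma},\\
a^3\Xi_4&=\varphi^\flat-\overline J-J_z,\\
a^2\sqrt\eps\,\Xi_5&=(A^2-\tr\Sigma)-\overline{(A^2-\tr\Sigma)}-\eps I\big((D+z\cdot\nabla)\tr\Sigma+2\Sigma:\nabla V+2\dv J\big).
\end{align*}
By \eqref{expand} and \eqref{expand2} it has the form $\Xi=\sqrt\eps\,\mathcal F(\Xi)$ with $\mathcal F$ regular. Iterate $N$ times, starting from $0$. By \eqref{lip}, the result satisfies $\Xi\prec\sqrt\eps$ and $\Xi-\sqrt\eps\,\mathcal F(\Xi)\prec\eps^{N/2}$. Only finitely many iterations are made, so the loss of derivatives in $\mathcal F$ does no harm.

From now on equalities hold up to negligible errors. The second, third and fourth lines give \eqref{m2}--\eqref{m4}. Since $\overline\zeta=0$, \eqref{m3} gives $\overline H=0$. So the first line gives \eqref{m1}. We have the identities
\[
Dz+z\cdot\nabla v=\nabla^\perp D\zeta+2z\cdot\nabla v,\qquad z\cdot\nabla v=-\dv(\zeta\nabla^\perp v).
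\]
With them, $\nabla^\perp$ of \eqref{m1} becomes
\[
(D+\eps^{-1}\partial_\tau)z+z\cdot\nabla v+\dv(z\otimes z+\Sigma-\hat R)+\nabla\tilde p=0.
\]
This is \eqref{fluct} for the quadruple $(v,p,\hat R,\varphi)$, the single angle $\tau$ and the symbols $z,\tilde p,\Sigma$. It yields \eqref{s1} for $(V,p+\tilde p,\Sigma)$. Lemma \ref{avg} and \eqref{m4} show that the mean in $\tau$ of \eqref{m5} holds. The last line of the system is the oscillating part of \eqref{m5}.
\end{proof}

\subsection{The new stress}

Fix this $\Xi$. By \eqref{m2}, the total material derivative along $V$ is $\widetilde D=\cD-\rho\,c\cdot\partial$, up to negligible coefficients. We have
\[
w_o,\ c\prec a,\qquad w_c\prec\frac a\rho,\qquad z,\ \tilde p\prec a^2,\qquad R_1,\ \pi_1\prec\frac a{\eps\rho}=a^4\eps^3,
\]
and each application of $\cD$ costs at most a factor $\eps^{-1}$. Equation \eqref{m5} with \eqref{expand}, and the gradient of \eqref{m2}, give
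\[
\cD A+A\av{W\cdot BW}\prec a^2,\qquad\cD K_j+B^\top K_j\prec a.
\]
By the chain rule,
\begin{equation}\label{force}
\cD w_o+w_o\cdot\nabla V-A\big((\cD s)f_0+f_B\big)\prec a^2.
\end{equation}

Let $F$ be the left side of \eqref{fluct} with $R'=R_1$. It has zero mean in $\theta$. We split it into three groups. The first is
\[
\rho A^2\big((W-C)\cdot\partial W+\partial\Pi\big),
\]
which vanishes by \eqref{tw}. The second is
\[
\cD w_o+w_o\cdot\nabla V+\rho\,(\partial\cdot R_1+\partial\pi_1),
\]
which is $\prec a^2$ by \eqref{cell} and \eqref{force}. The third is, apart from negligible terms,
\[
(\cD-\rho\,c\cdot\partial)w_c+w_c\cdot\nabla V+\rho\,\partial\cdot(w\otimes w-w_o\otimes w_o)+\dv(w\otimes w+R_1-\Sigma)+\nabla\pi,
\]
and each of its terms is $\prec a^2$. So $F\prec a^2$. Put
\begin{equation}\label{R2}
R_2=-\widetilde\cR F\prec\frac{a^2}\rho,\qquad R'=R_1+R_2\prec a^4\eps^3=\eps\,\delta_+.
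\end{equation}
The matrix $R_2$ is trace-free, $\av{R'}=0$, and \eqref{fluct} holds up to negligible errors.

\subsection{The new current}

We apply Lemma \ref{avg} to $(V,p+\tilde p,\Sigma,J)$ and $w,\pi,R'$. Here $e'=e_1$, and up to negligible terms
\begin{align*}
\cE={}&\rho\big((w_o-c)\cdot\partial e_1+R_1:\partial w_o\big)\\
&+\cD e_1+w\cdot\nabla e_1+\rho\,w_c\cdot\partial e_1+R':(\nabla V+\nabla w+\rho\,\partial w_c)+\rho R_2:\partial w_o+\mu.
\end{align*}
Each term in the first line has size $a^2/\eps$, which would be far too large. Their sum vanishes by the second equation in \eqref{cell}. In the second line, $\cD e_1\prec a^4\eps^2$, the last two terms are $\prec a^3$, and the others are $\prec a^4\eps^3$. Thus $\cE\prec a^3$. Also $J_w-J=\av{R_2w}\prec a^3/\rho$. So the current in \eqref{newstate} satisfies
\begin{equation}\label{phinew}
\varphi'\prec\frac{a^3}\rho=a^6\eps^4=\eps\,\delta_+^{3/2}.
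\end{equation}

\subsection{End of the proof}

Realize all symbols at $\tau=t/\eps$ and $\theta_j=\rho\Phi_j$, and put
\[
v_+=(V+w)^*,\qquad p_+=p+(\tilde p+\pi)^*,\qquad R_+^\circ=\delta_+\Id+(R')^*,\qquad\varphi_+^\circ=(\varphi')^*.
\]
The field $v_+-v$ is the skew gradient of a periodic function. So $v_+$ is divergence-free with zero mean. Write $f\prec_+h$ if $\|f\|_{v_+,\,1/(\mathsf M\rho),\,1/(\mathsf Ma\rho)}\le\mathsf Mh$. By Lemma \ref{real}, $F\prec h$ implies $F^*\prec_+h$, and $\nabla v_+\prec_+a\rho$.

\nextpar{The total energy}
By \eqref{param}, the left side of \eqref{s3} is, up to a negligible error, $\mathcal H(t,t/\eps)$, where
\[
\mathcal H(t,\tau)=\int\big(\tfrac12|V|^2+\tfrac12\tr\Sigma+\delta_+\big)\,dx.
\]
Up to negligible errors, \eqref{m3} gives $\overline{\mathcal H}=E$, and \eqref{s4} for the mean fields gives $(\partial_t+\eps^{-1}\partial_\tau)(\mathcal H-E)=0$. So, again up to such errors, $\mathcal H-E=(-\eps I\partial_t)^N(\mathcal H-E)$. This is negligible. Hence all three equations \eqref{s1}--\eqref{s3} hold for $(E,\mu)$ with errors that are negligible in the sense of $\prec_+$.

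\nextpar{The new pair $(E_+,\mu_+)$}
Lemma \ref{calc} applies to $v_+$ in the units $1/\rho$ and $1/(a\rho)$, with $L$ replaced by $\rho L$. It shows that, in these units, the first derivatives $\nabla$ and $\partial_t+v_+\cdot\nabla$ of the original coordinates $(x,t)$ are $\prec_+1$. By \eqref{data} and the chain rule, each such derivative of $\mu_+$, $\mu_+-\mu$ or $E_+-E$ costs a factor $\eps^{-1/2}\mathsf M$. The units $\ell_+,\ft_+$ in \eqref{newunits} are smaller by a factor $\eps$, which absorbs this cost.

Thus $\mu_+-\mu$ and $E_+-E$ are negligible in the norm $\|\cdot\|_{v_+,\ell_+,\ft_+}$. In the original variables, the norm of $\mu_+$ is at most
\[
\mathsf M\eps^{-1}\le\eps^{-2}\le\eps^{-2}\delta^{3/2}/\ell=\delta_+^{3/2}/\ell_+.
\]

\nextpar{Conclusion}
Apply Lemma \ref{fix} with $(E_+,\mu_+)$ to obtain $R_+$ and $\varphi_+$. By Lemma \ref{calc} this loses only fixed powers of $a$, so the corrections are negligible. Fix $N$ so large that they are smaller than the bounds in \eqref{R2} and \eqref{phinew}. Then, in the norm $\|\cdot\|_{v_+,\ell_+,\ft_+}$,
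\[
\|\nabla v_+\|\le\mathsf M\eps\,\ft_+^{-1},\qquad\|R_+-\delta_+\Id\|\le\mathsf M\eps\,\delta_+,\qquad\|\varphi_+\|\le\mathsf M\eps\,\delta_+^{3/2}.
\]
For $a\le a_*$ we have $\mathsf M\sqrt\eps\le r_0$, and \eqref{size} follows.

Finally, $|w_o|\le2a\sup|W|$, while $z$ and $w_c$ are $\prec a^2$. This gives the first bound in \eqref{incr}. The second follows from $v_+-v\prec_+a$, on writing $\partial_t=(\partial_t+v_+\cdot\nabla)-v_+\cdot\nabla$ in the original variables. The third follows from $\tilde p+\pi\prec a^2$. We have never integrated in $t$, so the construction is local in time. \qed

\section{Proof of Proposition \ref{start}}

Compatibility makes \eqref{s2} solvable for $\varphi$ by means of $\cR$. So the subsolution extends to a state for $(E,\mu)$. We modify this state finitely many times by shear flows. No control of frequencies is needed here.

\nextpar{One modification}
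Let $(v,p,R,\varphi)$ be a state. Let $\xi$ be a unit vector of rational direction, and put $b=\xi^\perp$. Let $A(x,t)$ be smooth, and let $U$ be a real trigonometric polynomial of degree $m$ with zero mean. We partition the velocity space as in \cite{DS13,Cho}: put $\chi_l=\chi(\eta^{-1}v\cdot\xi-l)$ for $l\in\Z$. Here $\chi\in C_c^\infty(-1,1)$, $0\le\chi\le1$, and either $\sum\chi_l^2=1$ or $\sum\chi_l^3=1$.

Use the phases $\rho\Phi_l$ with $\rho\xi\in\Z^2$ and $\Phi_l=n_l(\xi\cdot x-\eta lt)$. We take $n_l=1$ for even $l$ and $n_l=3m+1$ for odd $l$. All symbols below depend locally on two consecutive angles and have degree at most $3m$ in each. So $\partial$ does not vanish on any nonzero mode. Let $\Upsilon$ be the primitive of $U$ with zero mean, and put
\[
\mathsf U=A\sum_l\chi_lU(\theta_l),\qquad w=\tn^\perp\Big(A\sum_l\frac{\chi_l\Upsilon(\theta_l)}{\rho n_l}\Big)=\mathsf Ub+O_\eta(\rho^{-1}).
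\]
We write $o(1)$ for terms that tend to $0$ uniformly when first $\rho\to\infty$ and then $\eta\to0$.

On the support of $\chi_l$ we have $D\Phi_l=O(\eta)$ and $b\cdot\nabla\Phi_l=0$. Hence
\[
F=\widetilde Dw+w\cdot\nabla v+\tdv\big(w\otimes w-\av{w\otimes w}\big)=O(\eta\rho)+O_\eta(1).
\]
Take $\pi=0$ and $R'=R-\av{w\otimes w}-\widetilde\cR F$ in Lemma \ref{avg}. Then
\[
J_w=\tfrac12\av{\mathsf U^3}b+o(1),\qquad\cE=\rho\,(\xi\cdot Rb)\,\xi\cdot\partial\mathsf U+O(\eta\rho)+O_\eta(1).
\]
The errors in \eqref{s1}--\eqref{s3} are of arbitrarily high order in $\rho^{-1}$, and Lemma \ref{fix} removes them. We obtain a state for $(E,\mu)$ with
\begin{align}
R_{\rm new}&=R-A^2\av{U^2}\Big(\sum\chi_l^2\Big)b\otimes b+o(1),\label{softR}\\
\varphi_{\rm new}&=\varphi-\tfrac12A^3\av{U^3}\Big(\sum\chi_l^3\Big)b-\mathsf U^*(\xi\cdot Rb)\,\xi+o(1).\label{softphi}
\end{align}
Apart from the last correction, the changes in $v$ and in $v\otimes v+R$ are realizations of symbols of zero mean. They tend to $0$ in $H^{-1}$, uniformly in $t$, as $\rho\to\infty$.

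\nextpar{Reducing the stress}
By Nash's decomposition lemma \cite{Nash}, in the form of the Geometric Lemma of \cite{Cho} for $d=2$, we can write $\bar R-\delta\,\Id=\sum_iA_i^2\,b_i\otimes b_i$. The sum is finite, the $b_i$ are unit vectors of rational direction, and the $A_i$ are smooth functions of $\bar R$. Make one modification for each $i$, with $U=\sqrt2\cos\theta$ and $\sum\chi_l^2=1$.

By \eqref{softR}, the resulting stress is as close to $\delta\,\Id$ as we wish. By \eqref{softphi}, the resulting current satisfies $|\varphi|\le C_0$, with a constant $C_0\ge1$ that does not depend on this accuracy.

\nextpar{Reducing the current}
Write
\[
\varphi=\sum_{j=1,2}\ \sum_\pm A_{j,\pm}^3(\pm e_j),\qquad A_{j,\pm}=(C_0\pm\varphi_j/2)^{1/3},
\]
where $e_1,e_2$ are the coordinate vectors. Choose $U$ with $\av{U^3}=2$ and with $C_0^{2/3}\av{U^2}$ as small as we wish. A tall narrow bump, less its mean, has these properties, and so does a trigonometric approximation of it. This choice depends only on $C_0$, so we make it before fixing the accuracies above.

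Now make four modifications, with $b=\pm e_j$, $A=A_{j,\pm}$ and $\sum\chi_l^3=1$. By \eqref{softR}, the diagonal entries of $R$ stay close to $\delta$, and the off-diagonal entry stays $o(1)$. So the third term in \eqref{softphi} is $o(1)$, and the final current is $o(1)$.

All these operations are local in time, and the same choices serve for any two given subsolutions. \qed

\section{Fixing the parameters}

The choices are made in the following order.
\begin{enumerate}
\item The travelling waves are fixed once and for all. We choose $\eta'$ and then $\eta$ to obtain \eqref{tuned}. We choose $\gamma_0$ so that Step 2 applies and its list of operators is complete. Then we choose $A_3$, and then the neighbourhood of $K_0$.
\item Lemma \ref{geom} fixes $n$ and $r_0$, and $\sup|W|$ fixes $M_0$.
\item The exponent $\alpha$ determines $\kappa$. Then $N$ is chosen to beat the fixed powers of $a$ lost in Section 4. Then $a_*$ is chosen so that $a^{\kappa/2}$ beats the finitely many powers of $\log(1/a)$.
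\item The subsolution and $\sigma$ determine $\delta_0$. Then come the parameters of Section 5, then the scale of the first convolution, and finally $a_0$.
\end{enumerate}

\appendix

\section{Gevrey estimates}

A map is Gevrey if its derivatives of order $k$ are bounded by $C^{k+1}k!^2$. We use the following standard facts. The class is closed under products and compositions. The inverse and implicit function theorems hold in it, also between Banach spaces \cite{Ko79,Yam,RS}. Solutions of ordinary differential equations with Gevrey right side are Gevrey \cite{Ko80,RS}. The estimates for compositions and for differential equations follow from Fa\`a di Bruno's formula. They involve only the derivatives at the point in question, and their constants are polynomial in those of the data.

In Section 3 the implicit function theorem gives solutions of elliptic equations that are Gevrey in the parameters, with values in a Sobolev space. They are jointly Gevrey in the angles and the parameters. To see this, add to both sides of the equation a large multiple of the projection of the solution onto finitely many Fourier modes, so that the linearized left side becomes invertible. Regard the right side as given. Then apply the implicit function theorem to the translates of the solution, with the translation as an extra parameter.

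The next two lemmas use the units and notation of Section \ref{sec:maps}. For a trajectory $X(t)$ of $v$, lifted to $\R^2$, put $f_X(y,t)=f(X(t)+y,t)$. Then $\partial_t^k\partial_y^\beta f_X(0,t)=D^k\nabla^\beta f$. So $f\prec h$ is an ordinary Gevrey bound for all the functions $f_X$ at $y=0$.

\begin{lemma}\label{calc}
Assume $\nabla v\prec1$, $\dv v=0$, $\int v\,dx=0$ and $1\le L\le a^{-C}$.
\begin{enumerate}
\item If $f\prec h$ and $f'\prec h'$, then $ff'\prec hh'$, $\nabla f\prec h$ and $Df\prec h$. If $f\prec1$ takes values in a fixed compact subset of the domain of a Gevrey function $\mathcal F$, then $\mathcal F(f)\prec1$.
\item If $f\prec h$, then $\nabla^2\Delta^{-1}f\prec h$, $\nabla\Delta^{-1}f\prec Lh$, and the spatial mean of $f$ is $\prec h$. In particular $v\prec L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the corresponding facts for $f_X$. For $Df$ use $(Df)_X=\partial_tf_X+(v_X-\dot X)\cdot\nabla_yf_X$. The field $v_X-\dot X$ vanishes at $y=0$ and has gradient $(\nabla v)_X$.

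For (2), fix a time $t_0$. Along each trajectory, the derivative of the flow from time $t_0$ solves a linear equation with coefficient $\nabla v\prec1$. Integrating along a segment gives, for any two trajectories,
\begin{equation}\label{two}
|\partial_t^k(X-X')(t_0)|\le\mathsf M^kk!^2\,|(X-X')(t_0)|.
\end{equation}
Since $f_X(y,t)=f_{X'}(y+X(t)-X'(t),t)$, the bounds on $f_X$ extend from $y=0$ to $|y|\le1$.

Split the Green function with Gevrey cutoffs into an integrable piece supported in the unit ball and $O(1+\log L)$ dyadic pieces. For the first piece, let the derivatives fall on $f$ and use the bound just obtained. The Hessian of the $m$-th dyadic piece is $2^{-2m}\mathsf k_m(2^{-m}x)$, where the $\mathsf k_m$ are uniformly Gevrey and supported in a fixed ball. The flow preserves area, so this piece contributes to $(\nabla^2\Delta^{-1}f)_X(y,t)$ the term
\[
\int2^{-2m}\,\mathsf k_m\big(2^{-m}(y+X(t)-X_{x'}(t))\big)\,f(X_{x'}(t),t)\,dx',
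\]
where $X_{x'}$ is the trajectory with $X_{x'}(t_0)=x'$. By \eqref{two}, its derivatives at $(0,t_0)$ obey the required bound uniformly in $m$. The sum over $m$ costs a logarithm. For $\nabla\Delta^{-1}$, the $m$-th term has an extra factor $2^m$. Finally, $\partial_t\int f=\int Df$ and $v=\nabla^\perp\Delta^{-1}\curl v$.
\end{proof}

\begin{lemma}\label{real}
Assume $\nabla\Phi_j\prec1$ and $(D+\eps^{-1}\partial_\tau)\Phi_j\prec a$. Let $v_+=v+u^*$ for a symbol $u\prec a$. Then $\nabla v_+\prec_+a\rho$, and $F\prec h$ implies $F^*\prec_+h$.
\end{lemma}

The assumptions on the phases hold in Section 4 by \eqref{m2}.

\begin{proof}
Fix a point $(x_0,t_0)$. Let $X$ and $X_+$ be the trajectories of $v$ and $v_+$ through it. Use the coordinates
\[
\hat y=\rho\,(x-X(t)),\qquad\hat t=a\rho\,(t-t_0).
\]
We have $d\tau/d\hat t=(\eps a\rho)^{-1}\le1$. The $\hat y$-gradient of the realized phase $\rho\Phi_j$ is $\nabla\Phi_j$. Its $\hat t$-derivative on $\{\hat y=0\}$ is $a^{-1}(D+\eps^{-1}\partial_\tau)\Phi_j$. So all derivatives of positive order of the phases obey Gevrey bounds at the origin, with constants that are powers of $\log(1/a)$.

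By composition, the same holds for $h^{-1}F^*$ and for $\hat v=a^{-1}(v_+-\dot X)$ as functions of $(\hat y,\hat t)$. The curve $\hat Y=\rho(X_+-X)$ solves $d\hat Y/d\hat t=\hat v(\hat Y,\hat t)$ with $\hat Y(0)=0$. So it obeys such bounds at $\hat t=0$. Composing $h^{-1}F^*$ and $\nabla_{\hat y}\hat v=(a\rho)^{-1}\nabla v_+$ with $(\hat y,\hat t)\mapsto(\hat y+\hat Y(\hat t),\hat t)$ proves the lemma.
\end{proof}

\end{document}
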